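\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\lsup}[1]{{}^{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\let\gg\relax
\newcommand{\gg}{\mathfrak{g}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Orb}{Orb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{propn}[equation]{Proposition}
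\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}

\title[A uniform character expansion]
{A character expansion on a region independent of the representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each irreducible admissible representation of a reductive group over a finite extension of $\Q_p$ we attach a semisimple element of the Lie algebra, which plays the part of an infinitesimal character. Near any semisimple element of the group, the character is a linear combination of boundedly many Fourier transforms of orbital integrals determined by this invariant, on a region that does not depend on the representation. There is no hypothesis on $p$, on tameness, or on connectedness. For semisimple groups we deduce a formula, up to a bounded factor, for the formal degree of every discrete series representation. We also show that one compact set supports a nonzero matrix coefficient of every supercuspidal representation.
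\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Fix a finite extension $k$ of $\Q_p$ and a reductive $k$-group $\bG$, and write $G=\bG(k)$. The character $\Theta_\pi$ of an irreducible admissible complex representation $\pi$ of $G$ is a locally integrable function, locally constant on the regular set. If $\gamma\in G$ is semisimple and $\mm$ is the Lie algebra of its centralizer, then
\begin{equation}\label{eq:lce}
\Theta_\pi(\gamma\exp Y)=\sum_{\OO}c_\OO\,\hat\mu_\OO(Y)
\end{equation}
for all small $Y\in\mm$. Here $\OO$ runs over the nilpotent orbits in $\mm$, and $\hat\mu_\OO$ is the Fourier transform of the orbital integral. These results are due to Howe \cite{Howe74} and Harish-Chandra \cite{Queens}, and to Clozel \cite{Clozel87} when $\bG$ is not connected.

How small must $Y$ be? Under hypotheses on $p$, DeBacker \cite{DeBacker} showed that for $\gamma=1$ it is enough that the depth of $Y$ exceed the depth $\rho(\pi)$ of $\pi$. For tame $\gamma$, Adler and Korman \cite{AK} obtained the bound $\max\{\rho(\pi),2s(\gamma)\}$, where $s(\gamma)$ is the singular depth. The region must shrink as $\rho(\pi)$ grows, as one sees already for a torus. Thus \eqref{eq:lce} says less and less about deeper and deeper representations. The theory for real groups does not have this defect. There, Harish-Chandra's differential equations \cite{HC65} describe $\Theta_\pi$, in terms of the infinitesimal character, on regions that do not depend on $\pi$.

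We show that the same is true for $p$-adic groups, once the nilpotent orbits are replaced by orbits adapted to $\pi$. There is a constant $C$ depending only on $\bG$ and $k$, and for each $\pi$ there is a semisimple element $X_\pi\in\gg$, with the following properties. (The precise statement is Theorem~\ref{thm:main}.)
\begin{itemize}
\item For every semisimple $\gamma$, an identity of the form \eqref{eq:lce} holds \emph{for all $Y\in\mm$ whose eigenvalues have valuation at least $s(\gamma)+C$}. The sum has at most $C$ terms, and its orbits lie near the conjugacy class of $X_\pi$.
\item For $\gamma=1$, the sum is over the orbits with semisimple part $X_\pi$.
\end{itemize}
The prime $p$ is arbitrary, neither $\bG$ nor $\gamma$ need be tame, and $\bG$ need not be connected. As a special case, the nilpotent expansion holds beyond depth $\max\{\rho(\pi),s(\gamma)\}+C$ (Corollary~\ref{cor:depth}).

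In \S\ref{sec:discrete} we give three applications to connected semisimple groups. For most groups, no construction of all supercuspidal representations is known when $p$ is small, and we use none.
\begin{itemize}
\item The number of discrete series representations with $X_\pi$ in a given ball of radius one is bounded.
\item The formal degree of every discrete series representation is, up to a bounded factor, $\prod_\alpha\max\{1,|\alpha(X_\pi)|\}^{1/2}$, the product being over the absolute roots. This is an analogue of the Weyl dimension formula.
\item There is a compact subset of $G$ that supports a nonzero matrix coefficient of every supercuspidal representation. This is a consequence of the conjecture that supercuspidal representations are compactly induced, and we prove it unconditionally.
\end{itemize}

Expansions involving non-nilpotent orbits have a long history in the tame case. Murnaghan \cite{Murnaghan} found that many supercuspidal characters are, near the identity, multiples of a single $\hat\mu_\OO$; see also \cite{AD}. The closest earlier results are those of Kim and Murnaghan \cite{KM03,KM06}, who introduced expansions indexed by the orbits with a given semisimple part, and of Spice \cite{Spice}, who extended them to points other than the identity. They require $p$ to be large, and their regions depend on the depths occurring in a type for $\pi$. For $p$ large, formulas on larger regions are known for particular classes of supercuspidal representations \cite{DS,FKS}. For arbitrary $p$, Meyer and Solleveld \cite{MS} give neighborhoods of constancy at regular elements, which shrink with the depth of $\pi$. Other quantitative results, on supports of supercuspidal coefficients and on counting representations, are in \cite{GLMS,LS}.

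Our proof has two halves. In \S\S\ref{sec:cartan}--\ref{sec:homog} we show that, at a fixed resolution, an invariant distribution on the Lie algebra is determined by its values near finitely many Cartan subalgebras, and we expand it there. This combines Howe's contraction argument \cite{Howe74} with Harish-Chandra's semisimple descent. The descent is repeated once for each scale among the roots, as in \cite{KM06}, but compactness takes the place of tameness. In \S\ref{sec:traces} we identify the relevant values, in the case of a character, with traces on eigenspaces of certain compact open subgroups. These subgroups are coarse versions of those of Yu \cite{Yu}, and their eigenvectors resemble the minimal vectors of \cite{HNS}.

The price of this generality is that $C$ is not explicit, and that we do not compute the coefficients $c_\OO$. We do not treat fields of positive characteristic.

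\section{Notation and conventions}

Let $\mathfrak o$ be the ring of integers of $k$ and $\varpi$ a uniformizer. Let $|\cdot|$ be the normalized absolute value, extended to $\bar k$, and put $q=|\varpi|^{-1}$ and $c_0=|p|^2$. Fix a character $\psi$ of $k$ that is trivial on $\mathfrak o$ but not on $\varpi^{-1}\mathfrak o$.

Fix an embedding $\bG\subset\mathbf{GL}_N$. All of our algebraic groups are $k$-subgroups of $\mathbf{GL}_N$. For such a group $\bM$, we write $M=\bM(k)$ and $M^\circ=\bM^\circ(k)$, and $\mm$ is the Lie algebra of $M$. A left superscript denotes conjugation. If $\bM$ is reductive, then the form $\tr(XY)$ is nondegenerate on $\mm$, and we use it to identify $\mm$ with its dual. For a lattice $L\subset\mm$, put $L^\perp=\{X\in\mm\mid\tr(XL)\subset\mathfrak o\}$. We use the self-dual measure on $\mm$, and $\hat f(Y)=\int f(X)\psi(\tr XY)\,dX$. The characteristic function of a set $B$ is $1_B$.

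For a matrix $X$, let $|X|$ be the largest absolute value of an entry and $\sr(X)$ the largest absolute value of an eigenvalue. For a subspace $\vv$ and $r>0$, put
\[
\vv[r]=\{X\in\vv\mid |X|\le r\},\qquad \vv(r)=\{X\in\vv\mid\sr(X)\le r\}.
\]
The set $\mm(r)$ is open, closed, and $M$-invariant. The exponential map is injective on $\mm(c_0)$ and preserves measures there. The terms of degree $n$ in the Campbell--Hausdorff series are combinations of Lie monomials with coefficients of absolute value at most $|p|^{1-n}$ \cite[II, \S8]{Bourbaki}. The same then holds for products of three exponentials.

The letters $C$ and $c$ denote large and small positive constants, which may change from one occurrence to the next. They depend only on $k$, on the groups under discussion, and on finitely many auxiliary choices. They never depend on a representation, an element, or a radius. We write $x\asymp y$ if $cy\le x\le Cy$.

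We shall often use the following consequence of the contraction mapping theorem.

\begin{rmk}\label{rmk:contraction}
Let $B$ be a ball about $0$ in a finite-dimensional ultrametric normed $k$-space. Suppose that $\Phi\colon B\to B$ differs from the identity by a map with Lipschitz constant less than one. Then $\Phi$ is a bijective isometry. So it carries each ball in $B$ onto a ball of the same radius, and it preserves Haar measure.
\end{rmk}

\section{Some results of Harish-Chandra}\label{sec:HC}

In \S\S\ref{sec:HC}--\ref{sec:homog}, $\bM$ is a connected reductive group unless we say otherwise. For $f,f'\in C_c^\infty(\mm)$, write $f\equiv f'$ if $T(f)=T(f')$ for every $M$-invariant distribution $T$ on $\mm$. Let $\DD(r)$ be the space of $f\in C_c^\infty(\mm)$ that are invariant under translation by $\mm[r]$.

There are finitely many $M$-classes of Cartan subalgebras of $\mm$, and $\sr$ is a norm on each. By the Jacobson--Morozov theorem, the orbit of an element meets every neighborhood of its semisimple part. Hence
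\begin{equation}\label{eq:domain}
\mm(r)\subset\lsup{M}\mm[Cr].
\end{equation}
For semisimple $X$, let $\Orb(X)$ be the set of orbits of elements with semisimple part $X$. Its cardinality is bounded independently of $X$.

Each orbit $\OO$ carries an invariant measure $\mu_\OO$, which is a distribution on $\mm$ \cite{Rao}. We also write $\mu_Y$ or $\mu^M_Y$ for it, where $Y\in\OO$. The following are Theorems 4.4, 3.1, and 5.11 of \cite{Queens}. The last is stated there for a fixed $r$, and the general case follows by dilation.

\begin{thm}\label{thm:HC}
\begin{enumerate}
\item Each $\hat\mu_\OO$ is a locally integrable function, locally constant on the regular set.
\item If $\mu_Y(f)=0$ for all regular semisimple $Y$, then $f\equiv0$.
\item There is $C$ such that, for all $r$ and all $Y\in\mm[r]$, the distribution $\mu_Y$ agrees on $\DD(Cr)$ with a linear combination of nilpotent orbital integrals.
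\end{enumerate}
\end{thm}

We also recall semisimple descent \cite[Theorem 11]{HC70}. Let $\bH$ be the centralizer of a semisimple element of $\mm$, and let $\hh'$ be the set of $Y\in\hh$ such that $\ad Y$ is invertible on $\mm/\hh$. The map $(m,Y)\mapsto\lsup mY$ is a submersion on $M\times\hh'$. So an invariant distribution $T$ on $\mm$ pulls back to $dm\otimes T_H$, where $T_H$ is an $H$-invariant distribution on $\hh'$. Explicitly, let $\alpha$ be a compactly supported probability measure on $M$, let $\phi\in C_c^\infty(\hh')$, and suppose that the image of $\alpha\otimes\phi(Y)\,dY$ is $f(X)\,dX$ with $f\in C_c^\infty(\mm)$. Then
\begin{equation}\label{eq:descent}
T(f)=T_H(\phi).
\end{equation}
(If $\alpha$ is not smooth, convolve it on the left with the Haar measure of a compact open subgroup. This does not change $T(f)$.) If $T=\mu_\OO$, then $T_H$ is a positive measure carried by $\OO\cap\hh'$, and it is nonzero near each point of that set.

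\section{Frames and weighted norms}

A subalgebra $\ttt$ is \emph{toral} if it is commutative and consists of semisimple elements. A \emph{frame} for $\ttt$ is a basis $b$ of $\bar k^N$ in which $\ttt$ is diagonal. Let $|X|_b$ be the largest absolute value of an entry of $X$ in this basis, and let $\vv[r]_b$ be the corresponding ball. Only finitely many frames will occur, so $|X|_b\asymp|X|$.

\begin{lem}\label{lem:spectra}
If $Z$ is diagonal in $b$ and $|E|_b\le r$, then each closed disc of radius $r$ in $\bar k$ contains equally many eigenvalues of $Z$ and of $Z+E$.
\end{lem}

\begin{proof}
Let $a$ be a center of the disc, and take $x$ with $|x-a|$ slightly greater than $r$. Then $|(x-Z)^{-1}E|_b<1$, so $|\det(x-Z-E)|=|\det(x-Z)|$. As a function of $|x-a|$, each side is a monomial whose degree is the number of eigenvalues in the disc.
\end{proof}

Fix $Z\in\ttt$, with diagonal entries $z_i$, and fix $R>0$. Define
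\[
\omega_{ij}=\max\{1,|z_i-z_j|/R\}^{1/2},\qquad
\|X\|_\pm=\max_{i,j}\,\omega_{ij}^{\pm1}|X_{ij}|.
\]
We call these the \emph{norms attached to $(Z,R)$}, and write $\vv[r]_\pm$ for their balls. We have $\|X\|_-\le|X|_b\le\|X\|_+$. Since $\omega_{ij}\le\omega_{il}\omega_{lj}$ and $|z_i-z_j|\le R\omega_{ij}^2$, we also have
\begin{equation}\label{eq:norms}
\begin{gathered}
\|YY'\|_+\le\|Y\|_+\|Y'\|_+,\qquad
\|YX\|_-,\ \|XY\|_-\le\|Y\|_+\|X\|_-,\\
|\tr XY|\le\|X\|_-\|Y\|_+,\qquad
\|[Z,Y]\|_-\le R\|Y\|_+.
\end{gathered}
\end{equation}

Let $\vv\supset\ttt$ be the Lie algebra of a reductive group. Grouping the entries according to the value of $\omega_{ij}$ gives a decomposition $\vv=\bigoplus_\omega\vv_\omega$. It is defined over $k$, because it groups the eigenvalues of $\ad Z$ by absolute value. It is orthogonal for the trace form, and $\|X\|_\pm=\max_\omega\omega^{\pm1}|X_\omega|_b$. Each $\vv_\omega$ is a sum of weight spaces for $\ttt$, so only finitely many subspaces arise as $Z$ and $R$ vary. Therefore, uniformly in $Z$, $R$, and $\epsilon$,
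\begin{equation}\label{eq:dual}
\vv[\epsilon]_+^\perp\subset\vv[C/\epsilon]_-,\qquad
\vol\vv[\epsilon]_+\asymp\prod_\omega(\epsilon/\omega)^{\dim\vv_\omega}.
\end{equation}

Now suppose that $\ttt\subset\mm$. Let $\hh$ be the summand of $\mm$ with $\omega=1$, and $\hh^\perp$ the sum of the others. The three norms agree on $\hh$. For $V\in\hh^\perp$, let $U\in\hh^\perp$ be the solution of $[U,Z]=V$. Then $|U|_b\le|V|_b/R$ and $\|U\|_+=\|V\|_-/R$. If $\|V\|_-\le c_0R$, then $u_V:=\exp U\in M$ is defined, and conjugation by $u_V$ preserves all three norms.

\begin{lem}\label{lem:chart}
For $V\in\hh^\perp$ and $Y\in\hh$, put $\Phi(V+Y)=\lsup{u_V}(Z+Y)-Z$. Then $\Phi$ is a bijective isometry of $\mm[c_0R]_b$ for $|\cdot|_b$, and of $\mm[c_0R]_-$ for $\|\cdot\|_-$. It fixes $\hh[c_0R]_b$ pointwise.
\end{lem}

\begin{proof}
We have
\[
\Phi(V+Y)-(V+Y)=\sum_{n\ge1}(\ad U)^n\Bigl(\frac{Y}{n!}+\frac{V}{(n+1)!}\Bigr).
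\]
For either norm, the $n$th term comes from an $(n+1)$-linear map of norm at most $|p|^{-n}R^{-n}$, by \eqref{eq:norms}. So its Lipschitz constant on the ball is at most $|p|^n$, and Remark~\ref{rmk:contraction} applies.
\end{proof}

\begin{cor}\label{cor:chart}
Let $r\le c_0R$.
\begin{enumerate}
\item $Z+\mm[c_0R]_-\subset\lsup M(Z+\hh[c_0R]_b)$.
\item If $|Z'-Z|_b\le c_0R$, then $Z'$ is conjugate to some $Z+Y$ with $Y\in\hh$ and $|Y|_b\le|Z'-Z|_b$, by an element that preserves $\mm[r]_b$.
\item For $Y\in\hh[c_0R]_b$, the function $1_{Z+Y+\mm[r]_-}$ is congruent to a positive multiple of $1_{Z+Y+\mm[r]_b}$.
\end{enumerate}
\end{cor}

\begin{proof}
The first two statements are immediate. The map $\Phi$ carries $Y+\mm[r]_-$ onto itself. So each point of $Z+Y+\mm[r]_-$ has the form $\lsup{u_V}(Z+Y')$ with $Y'\in Y+\hh[r]_b$. The coset of $\mm[r]_b$ through this point is $\lsup{u_V}(Z+Y+\mm[r]_b)$, which proves (3).
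\end{proof}

\section{Uniform descent}

Let $\ttt$ be a Cartan subalgebra of $\mm$ with frame $b$. For $X\in\ttt$, let $\delta(X)$ be the least absolute value of a nonzero eigenvalue of $\ad X$ on $\mm$, or $\infty$ if there is none. Let $\bH$ be the centralizer of $X$. It is connected, and belongs to a finite list depending on $\ttt$. If $R<\delta(X)$, then its Lie algebra is the space $\hh$ attached above to $(X,R)$.

\begin{lem}\label{lem:descent}
Suppose that $R<|N!|\,\delta(X)$.
\begin{enumerate}
\item If $m\in M$ conjugates one element of $X+\hh(R)$ to another, then $m\in H$.
\item For each invariant distribution $T$ on $\mm$ there is an $H$-invariant distribution $T'$ on $\hh$ such that
\[
T(1_{X+Y+\mm[r]_b})=\vol(\hh^\perp[r]_b)\,T'(1_{Y+\hh[r]_b})
\]
for all $Y\in\hh[c_0R]_b$ and $r\le c_0R$. If $T=\mu_{X+Y_0}$ with $Y_0\in\hh(R)$, then $T'$ is a positive multiple of $\mu^H_{Y_0}$.
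\end{enumerate}
\end{lem}

\begin{proof}
(1) Pass to semisimple parts and conjugate by $\bH(\bar k)$. We may then assume that both elements lie in $\ttt\otimes\bar k$. Their centralizers lie in $\bH$, so we may assume that $m$ represents an element $w$ of the Weyl group. Then $\sr(wX-X)\le R$. The order of $w$ divides $N!$, since $w$ permutes the weights of $\bar k^N$. So the average $X'$ of $X$ over the group generated by $w$ satisfies $\sr(X'-X)<\delta(X)$. Hence every root that vanishes on $X'$ vanishes on $X$. The stabilizer of $X'$ is generated by the reflections in such roots, so $w$ fixes $X$.

(2) The set $X+\hh(R)$ is open, closed, $H$-invariant, and contained in $\hh'$. Restrict $T_H$ to it, extend by zero, and translate by $-X$. This defines $T'$. The map $\Phi$ of Lemma~\ref{lem:chart} carries $\hh^\perp[r]_b+(Y+\hh[r]_b)$ onto $Y+\mm[r]_b$ and preserves measure. So the formula follows from \eqref{eq:descent}, with $\alpha$ the image under $V\mapsto u_V$ of the normalized measure on $\hh^\perp[r]_b$. The last statement follows from (1).
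\end{proof}

\begin{lem}\label{lem:gap}
Given $A\ge1$, there is $C$ with the following property. For all $Z\in\ttt$ and $r>0$, there exist $r_1\in[r,Cr]$ and $X\in\ttt$ with
\[
|X-Z|\le r_1,\qquad\delta(X)\ge Ar_1.
\]
One can find a single $r_1$ that serves for two elements of two Cartan subalgebras. If $Z=0$, one can take $X=0$.
\end{lem}

\begin{proof}
Let $A'$ be large. There are boundedly many roots, so there is $r'\in[r,Cr]$ such that no $|\alpha(Z)|$ lies in $(r',A'r']$. Let $X$ be the projection of $Z$ to the common kernel of the roots with $|\alpha(Z)|\le r'$, along the span of their coroots. It is defined over $k$, and $|X-Z|\le C'r'$ with $C'$ independent of $A'$. For the remaining roots, $|\alpha(X)|=|\alpha(Z)|>A'r'$. Take $r_1=C'r'$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $\bM$ be reductive but not necessarily connected, and let $\TT$ be a finite family of toral subalgebras of $\mm$. There exist $C$ and a finite set $\mathcal F\subset M$ with the following property. If $Z$ and $Z'$ lie in members of $\TT$, and $Z+\mm[r]$ meets $\lsup M(Z'+\mm[r])$, then $|Z-\lsup mZ'|\le Cr$ for some $m\in\mathcal F$.
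\end{lem}

\begin{proof}
After enlarging $\TT$, we may assume that $\bM$ is connected and that $\TT$ consists of Cartan subalgebras. Apply Lemma~\ref{lem:gap} with $A$ large, to obtain $r_1$, $X$, and $X'$. Let $\bH$ and $\bH'$ be the centralizers of $X$ and $X'$. By Corollary~\ref{cor:chart}(2), there exist $m\in M$, $Y\in\hh$, and $Y'\in\hh'$ (here $\hh'$ is the Lie algebra of $H'$) with
\[
X+Y=\lsup m(X'+Y'),\qquad |Y|,\,|Y'|\le C'r_1,
\]
where $C'$ is independent of $A$. The eigenvalues of $\ad(X+Y)$ have absolute value at most $C'r_1$ on $\hh$, and at least $Ar_1$ on $\hh^\perp$. The same holds for $X'+Y'$. Hence $\lsup m\hh'=\hh$.

Since $H$ has finite index in its normalizer, the elements $m$ with this property form finitely many cosets $Hm_i$. There are finitely many pairs $(H,H')$, and we let $\mathcal F$ consist of all the $m_i$. If $m\in Hm_i$, then $\lsup{m_i}X'=\lsup mX'$, and
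\[
\lsup{m_i}X'-X=Y-\lsup mY'
\]
is central in $\hh$. So $Y$ commutes with $\lsup mY'$, and $\sr(\lsup{m_i}X'-X)\le C'r_1$. As $\sr$ is a norm on the center of $\hh$, the lemma follows.
\end{proof}

\section{Reduction to Cartan subalgebras}\label{sec:cartan}

We begin with Howe's contraction argument (compare \cite{Howe74} and \cite[Part II]{Queens}). It is essential that it involves no loss of resolution.

\begin{lem}\label{lem:howe}
Let $\bM$ be semisimple. There exist a lattice $L\subset\mm$, an open neighborhood $\mathcal U$ of the set of nilpotent elements of $L\smallsetminus\varpi L$, and an integer $n_0$, with the following property. If $n\ge n_0$ and $Z\in\varpi^{-n}\mathcal U$, then $1_{Z+L}$ is congruent to an $L$-invariant function supported in $\varpi^{1-n}L$.
\end{lem}

\begin{proof}
Let $S$ be a maximal split torus, $x$ a special vertex of its apartment, $K$ the stabilizer of $x$, and $L$ the Moy--Prasad lattice $\mm_{x,0}$. Then $L$ is stable under $K$ and is the sum of its intersections with the weight spaces of $S$. By the Iwasawa decomposition, every parabolic subgroup contains a $K$-conjugate of $S$.

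By compactness it is enough to work near one nilpotent element $E\in L\smallsetminus\varpi L$. Let $\uu$ be the nilradical of its Jacobson--Morozov parabolic subalgebra, so that $E\in\uu\subset[\mm,E]$. This parabolic is defined by a cocharacter $\lambda$ of a $K$-conjugate of $S$, and $L$ is graded by $\lambda$. Put $a=\lambda(\varpi)$ and $L'=\lsup{a^{-1}}L$. Then
\[
\lsup aE\in\varpi L,\qquad L+L'=L+(L'\cap\uu).
\]
Choose a lattice $\Lambda$ with $[\Lambda,E]\supset L'\cap\uu$. Let $Z=\varpi^{-n}E'$, where $E'$ is so close to $E$ that $[\Lambda,E'-E]\subset L$ and $\lsup aE'\in\varpi L$. For $n$ large and $Y\in\Lambda$, conjugation by $\exp(\varpi^nY)$ carries $Z+L$ to $Z+[Y,E]+L$. Thus all cosets of $L$ in $Z+L+L'$ are conjugate. So $1_{Z+L}$ is congruent to a multiple of $1_{Z+L+L'}$, and hence to a multiple of the characteristic function of $\lsup aZ+\lsup aL+L$. This set lies in $\varpi^{1-n}L$ when $n$ is large.
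\end{proof}

\begin{defn}
Given a finite family $\TT$ of Cartan subalgebras and a constant $C_1$, an \emph{$r$-cell} is a coset of $\mm[r]$ contained in $Z+\mm[C_1r]$ for some element $Z$ of a member of $\TT$. We call any such $Z$ a \emph{center} of the cell.
\end{defn}

\begin{propn}\label{propn:cells}
One can choose $\TT$ and $C_1$ so that the following holds for all $r$ and $r'$. Every $f\in\DD(C_1r)$ supported in $\mm[r']$ is congruent to a linear combination of characteristic functions of $r$-cells contained in $\mm[C_1r']$.
\end{propn}

\begin{proof}
By dilation, it is enough to prove the following for one lattice $L$. For $n\ge0$ and $Z\in\varpi^{-n}L$, the function $1_{Z+L}$ is congruent to a function in $\DD(c)$ supported in
\[
\mm[Cq^n]\cap\bigcup_{\ttt\in\TT}(\ttt+\mm[C]).
\]
We use induction on $\dim\bM$. Translation by the center commutes with conjugation, so we may assume that $\bM$ is semisimple and nontrivial. Take $L$ and $\mathcal U$ from Lemma~\ref{lem:howe}. There is nothing to prove if $n$ is bounded. So, after using that lemma repeatedly, we may assume that $n$ is large and that $\varpi^nZ$ lies in the compact set $\Sigma=L\smallsetminus(\varpi L\cup\mathcal U)$. It is enough to treat a neighborhood of each point of $\Sigma$.

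The semisimple part $X$ of such a point is nonzero, so its centralizer $\bH$ is a proper subgroup. Choose a Cartan subalgebra containing $X$, a frame $b$, and $R<|N!|\,\delta(X)$. Let $\eta$ be small compared with $R$, in a way that depends on the constant $C_1$ for $\bH$. Some $m\in M$ conjugates a neighborhood of our point into $X+\mm[\eta]_b$. Put $X_n=\varpi^{-n}X$. For $n$ large, $\lsup m(Z+L)$ lies in $X_n+\mm[q^n\eta]_b$, and it is a union of cosets of $\mm[r_1]_b$ with $r_1$ independent of $n$. By Corollary~\ref{cor:chart}(2), applied to $(X_n,q^nR)$, each of these cosets is conjugate to some $X_n+Y+\mm[r_1]_b$ with $Y\in\hh[q^n\eta]_b$.

By induction, $1_{Y+\hh[r_1]_b}$ is congruent for $H$ to a combination of functions $1_{Y_i+\hh[r_2]_b}$. Here $r_2$ is independent of $n$, and each $Y_i$ is at bounded distance from one of finitely many Cartan subalgebras of $\hh$. By the choice of $\eta$, each $Y_i$ lies in $\hh[c_0q^nR]_b$. By Lemma~\ref{lem:descent}(2), $1_{X_n+Y+\mm[r_1]_b}$ is congruent for $M$ to a combination of the functions $1_{X_n+Y_i+\mm[r_2]_b}$. Every Cartan subalgebra of $\hh$ is a Cartan subalgebra of $\mm$ and contains $X_n$, so we are done.
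\end{proof}

For each $\bM$, fix $\TT$ and $C_1$ as in the proposition.

\section{Homogeneity}\label{sec:homog}

The first result of this section is a Shalika germ expansion whose radius of validity does not depend on the point about which one expands.

\begin{propn}\label{propn:germs}
Let $\ttt$ be a Cartan subalgebra of $\mm$. There is $C$ such that, for all $Z\in\ttt$ and $r>0$, there exists $X\in\ttt$ with $|X-Z|\le Cr$ and with the following property. If $f\in\DD(Cr)$ and $\mu_\OO(f)=0$ for all $\OO\in\Orb(X)$, then $\mu_Y(f)=0$ for all $Y\in Z+\mm[r]$. If $Z=0$, one can take $X=0$.
\end{propn}

\begin{proof}
We shall choose a large constant $A'$, and then a larger constant $A$. Take $r_1$ and $X$ from Lemma~\ref{lem:gap}, and let $\bH$ be the centralizer of $X$. Put $r_2=A'r_1$ and $\Omega=\lsup M(X+\mm[r_1])$. This set contains $Z+\mm[r]$ and every orbit in $\Orb(X)$. Let $f\in\DD(C_1r_2)$ be annihilated by $\mu_\OO$ for all $\OO\in\Orb(X)$. We show that its orbital integrals vanish on $\Omega$.

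By Proposition~\ref{propn:cells}, we may assume that $f$ is a combination of characteristic functions of $r_2$-cells. We may discard the cells that miss $\Omega$. By Lemma~\ref{lem:rigid}, each remaining cell is conjugated into $X+\mm[C'r_2]_b$ by an element of a fixed finite set. Its image is a union of cosets of $\mm[r_3]_b$, where $r_3=r_2/C'$. The constant $C'$ does not depend on $A$ or $A'$. Put $R=C'r_2/c_0$, and take $A$ so large that $R<|N!|\,Ar_1$. By Corollary~\ref{cor:chart}(2), we may assume that
\[
f=\sum_ia_i1_{X+Y_i+\mm[r_3]_b},\qquad Y_i\in\hh[c_0R]_b.
\]
Put $\phi=\sum_ia_i1_{Y_i+\hh[r_3]_b}$. By Lemma~\ref{lem:descent}(2), $\mu_{X+Y}(f)$ is a positive multiple of $\mu_Y^H(\phi)$ for all $Y\in\hh(R)$. So the nilpotent orbital integrals of $\phi$ vanish.

By Corollary~\ref{cor:chart}(2), every element of $\Omega$ is conjugate to some $X+Y$ with $Y\in\hh[C''r_1]$, where $C''$ is also independent of $A$ and $A'$. Now $r_3/r_1=A'/C'$, and there are finitely many possibilities for $\bH$. So if $A'$ is large, then Theorem~\ref{thm:HC}(3) gives $\mu^H_Y(\phi)=0$ for all such $Y$.
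\end{proof}

The second result shows that an invariant distribution sees only the orbits near those cells on which it is nonzero.

\begin{propn}\label{propn:blocks}
There is $C$ with the following property. Let $T$ be an invariant distribution on $\mm$, let $r>0$, and let $\mathcal Z$ be the set of centers of the $r$-cells $B$ with $T(1_B)\ne0$. If $f\in\DD(C_1r)$ and $\mu_Y(f)=0$ for all $Y\in\mathcal Z+\mm[Cr]$, then $T(f)=0$.
\end{propn}

\begin{proof}
Form a graph whose vertices are the $r$-cells, joining two cells if they contain conjugate elements. By Lemma~\ref{lem:spectra}, there is $C'$ such that the centers of adjacent cells have equally many eigenvalues in each disc of radius $C'r$. So the eigenvalues of all the centers in a given connected component lie in a fixed set of at most $N$ such discs. In each member of $\TT$, these centers therefore lie in at most $N^N$ balls of radius $C'r$. Hence the components have bounded cardinality.

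Call a cell \emph{active} if its component contains a cell $B$ with $T(1_B)\ne0$. Let $\Omega$ be the union of the conjugates of the active cells. Applying Lemma~\ref{lem:rigid} a bounded number of times, we see that $\Omega\subset\lsup M(\mathcal Z+\mm[Cr])$.

By Proposition~\ref{propn:cells}, $f\equiv f_1+f_2$, where $f_1$ involves only active cells and $f_2$ only inactive ones. Then $T(f_2)=0$. An orbit in $\Omega$ misses the support of $f_2$, so on such an orbit the integral of $f_1$ equals that of $f$, which is zero. An orbit outside $\Omega$ misses the support of $f_1$. By Theorem~\ref{thm:HC}(2), $T(f_1)=0$.
\end{proof}

\section{Singular depth and partial traces}\label{sec:traces}

From now on, $\bG$ is an arbitrary reductive group, $\pi$ is an irreducible admissible representation of $G$, the element $\gamma\in G$ is semisimple, and $\bM$ is its centralizer. We apply the previous sections to $\bM^\circ$.

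The subgroups $\bM$ that arise fall into finitely many $G$-conjugacy classes. Over $\bar k$ this is the finiteness of the set of isotropy types of closed orbits \cite{Luna}, and one descends to $k$ by the finiteness of Galois cohomology \cite{BoSe}. Our results are invariant under conjugation of $\gamma$, so we assume that $\bM$ belongs to a fixed finite set of representatives. For each $\bM$ and each $\ttt$ in the corresponding family $\TT$, fix a frame for $\ttt$ that also diagonalizes the center of $\bM$. Then $\gamma$ is diagonal in this frame. In this way all of our constants become independent of $\gamma$.

Write $\gg=\mm\oplus\mm^\perp$, where $\mm^\perp$ is the image of $1-\Ad\gamma$. As in \cite{AK}, the \emph{singular depth} $s(\gamma)$ is defined by
\[
\sigma:=q^{s(\gamma)}=\max_\lambda\{1,|\lambda-1|^{-1}\},
\]
where $\lambda$ runs over the eigenvalues of $\Ad\gamma$ on $\mm^\perp$.

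If $Y\in\mm(c_0/\sigma)$, then $1-\Ad(\gamma\exp Y)$ is invertible on $\mm^\perp$. So $(g,Y)\mapsto\lsup g(\gamma\exp Y)$ is a submersion on $G\times\mm(c_0/\sigma)$, and
\[
\theta(Y):=\Theta_\pi(\gamma\exp Y)
\]
is a locally integrable, $M$-invariant function on $\mm(c_0/\sigma)$. Extend it by zero, and let $T_\gamma$ be the invariant distribution on $\mm$ whose Fourier transform is $\theta$. For a lattice $\Lambda\subset\mm$ and $X\in\mm$, we have
\begin{equation}\label{eq:average}
T_\gamma(1_{X+\Lambda^\perp})=\frac1{\vol\Lambda}\int_\Lambda\theta(Y)\psi(-\tr XY)\,dY.
\end{equation}

\begin{defn}
A \emph{pair} $(\aaa,X)$ consists of a lattice $\aaa\subset\gg(c_0)$ and an element $X\in\gg$, such that $\exp\aaa$ is a group and $\chi_X(\exp Y):=\psi(\tr XY)$ is a character of it. The pair \emph{occurs} in $\pi$ if the $\chi_X$-eigenspace of $\exp\aaa$ in $\pi$ is nonzero. We write $E_{\aaa,X}$ for the projection onto this eigenspace.
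\end{defn}

\begin{lem}\label{lem:intertwine}
If $E_{\aaa,X}\,\pi(g)\,E_{\aaa',X'}\ne0$, then $X+\aaa^\perp$ meets $\lsup g(X'+\aaa'^\perp)$. If both pairs occur in $\pi$, then there is such a $g$.
\end{lem}

\begin{proof}
The characters $\chi_X$ and $\lsup g\chi_{X'}$ agree on $\exp(\aaa\cap\lsup g\aaa')$. So $X-\lsup gX'$ lies in $(\aaa\cap\lsup g\aaa')^\perp=\aaa^\perp+\lsup g\aaa'^\perp$. The second statement follows from the irreducibility of $\pi$.
\end{proof}

\begin{lem}\label{lem:trace}
Let $Z\in\ttt\in\TT$, and use the norms attached to $(Z,R)$. Suppose that $\sigma\epsilon\le c_0$ and $R\sigma\epsilon^2\le|p|$. Let $X\in\mm$ satisfy $\|X-Z\|_-\le R$, and put $\aaa=\gg[\epsilon]_+$. Then $(\aaa,X)$ is a pair, and
\[
\tr\bigl(E_{\aaa,X}\,\pi(\gamma)\bigr)=T_\gamma\bigl(1_{X+\mm[\epsilon]_+^\perp}\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{eq:norms}, for all $Y_1,Y_2\in\gg$,
\begin{equation}\label{eq:phase}
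|\tr(X[Y_1,Y_2])|=|\tr([X,Y_1]Y_2)|\le R\|Y_1\|_+\|Y_2\|_+.
\end{equation}
Together with the Campbell--Hausdorff formula, this shows that $(\aaa,X)$ is a pair.

Since $\gamma$ is diagonal, $\aaa=\mm^\perp[\epsilon]_+\oplus\mm[\epsilon]_+$. Take $P$ in the first summand and $Y$ in the second. Let $U\in\mm^\perp$ solve $U-\lsup\gamma U=P$, and put $U'=\lsup\gamma U$. Working entry by entry, we see that $\|U\|_+$ and $\|U'\|_+$ are at most $\sigma\|P\|_+$. Define
\[
\Psi(P+Y)=\log\bigl(\exp(U'+P)\exp(Y)\exp(-U')\bigr),
\]
so that
\begin{equation}\label{eq:conj}
\exp(\Psi(P+Y))\,\gamma=\lsup{\exp U}(\gamma\exp Y).
\end{equation}
Expand $\Psi$ as a Lie series in $U'$, $P$, and $Y$. Its linear part is $P+Y$. Every nonzero monomial of degree $n\ge2$ involves $P$ or $Y$. So the part of degree $n$ has Lipschitz constant at most $(\sigma\epsilon/|p|)^{n-1}<1$ on $\aaa$. By Remark~\ref{rmk:contraction}, $\Psi$ is a measure-preserving bijection of $\aaa$.

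By \eqref{eq:phase}, the trace of $X$ against the part of degree $n\ge2$ has absolute value at most $R\epsilon(\sigma\epsilon/|p|)^{n-1}\le1$. Also $\tr XP=0$, since $X\in\mm$. Hence
\[
\chi_X(\exp\Psi(P+Y))=\psi(\tr XY).
\]
The left side of the desired identity is the average of $\Theta_\pi(a\gamma)\chi_X(a)^{-1}$ over $a\in\exp\aaa$. Substitute $a=\exp\Psi(P+Y)$, and use \eqref{eq:conj} and \eqref{eq:average}.
\end{proof}

\begin{propn}\label{propn:occurs}
There are constants $C_2$ and $C$ with the following property. Let $r\ge C_2\sigma$, and let $Z$ be a center of an $r$-cell $B$ with $T_\gamma(1_B)\ne0$. Then some pair $(\aaa,X)$ with
\[
X+\aaa^\perp\subset\lsup G(Z+\gg[Cr])
\]
occurs in $\pi$. More precisely, there are $R\asymp r$ and $\epsilon\asymp1/r$ such that $\aaa=\gg[\epsilon]_+$ and $\|X-Z\|_-\le R$, for the norms attached to $(Z,R)$.
\end{propn}

\begin{proof}
Choose $r_1\asymp r$ with $\mm[r_1]_b\subset\mm[r]$, and $R\asymp r$ with $r_1\le c_0R$ and $B\subset Z+\mm[c_0R]_b$. Then $T_\gamma$ is nonzero on some coset of $\mm[r_1]_b$ in $B$. By parts (2) and (3) of Corollary~\ref{cor:chart}, it is nonzero on some coset $B'$ of $\mm[r_1]_-$ in $Z+\mm[c_0R]_-$.

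By \eqref{eq:dual}, we can choose $\epsilon\asymp1/r$ so that $\mm[\epsilon]_+^\perp\subset\mm[r_1]_-$ and $\gg[\epsilon]_+^\perp\subset\gg[r_1]_-$, the duals being taken in $\mm$ and in $\gg$ respectively. Then $T_\gamma$ is nonzero on some coset $X+\mm[\epsilon]_+^\perp$ in $B'$. Both $\sigma\epsilon$ and $R\sigma\epsilon^2$ are $\asymp\sigma/r$. So Lemma~\ref{lem:trace} applies if $C_2$ is large, and it shows that $(\gg[\epsilon]_+,X)$ occurs in $\pi$. Finally, $X+\aaa^\perp\subset Z+\gg[c_0R]_-$, and we apply Corollary~\ref{cor:chart}(1) to $\bG^\circ$.
\end{proof}

\section{The Main Theorem}

The identities below are identities of locally integrable functions. They hold pointwise wherever $\gamma\exp Y$ is regular, since both sides are locally constant there.

\begin{thm}\label{thm:main}
Let $\bG$ be a reductive group over a finite extension $k$ of $\Q_p$. There exist a constant $C$ and a finite family of Cartan subalgebras of $\gg$ such that, to every irreducible admissible representation $\pi$ of $G$, one can attach an element $X_\pi$ of one of these subalgebras with the following properties.
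\begin{enumerate}
\item There are complex numbers $c_\OO$ such that
\[
\Theta_\pi(\exp Y)=\sum_\OO c_\OO\,\hat\mu_\OO(Y)\qquad\text{for $Y\in\gg(1/C)$},
\]
where $\OO$ runs over the $G^\circ$-orbits of elements whose semisimple part is $G$-conjugate to $X_\pi$.
\item Let $\gamma\in G$ be semisimple, with centralizer $M$, and let $r\ge q^{s(\gamma)}$. There is a set $\mathcal S$ of at most $C$ orbits of $M^\circ$ in $\mm$, each meeting $\lsup G(X_\pi+\gg[Cr])$, and there are complex numbers $c_\OO$, such that
\[
\Theta_\pi(\gamma\exp Y)=\sum_{\OO\in\mathcal S}c_\OO\,\hat\mu_\OO(Y)\qquad\text{for $Y\in\mm(1/(Cr))$}.
\]
\item In \textup{(2)}, a single set $\mathcal S$ serves for all $\pi'$ with $|X_{\pi'}-X_\pi|\le r$. If $|X_\pi|\le r$, one can take $\mathcal S$ to be the set of nilpotent orbits.
\end{enumerate}
\end{thm}

\begin{proof}
We first observe that it is enough to expand $T_\gamma$. Suppose that $T_\gamma=\sum c_\OO\mu_\OO$ on $\DD(r')$. The Fourier transform of a function supported in $\mm[1/r']$ lies in $\DD(r')$. So $\theta=\sum c_\OO\hat\mu_\OO$ on $\mm[1/r']$, and hence on $\mm(c/r')$ by \eqref{eq:domain}. By linear algebra, such an expansion exists as soon as $T_\gamma$ annihilates every $f\in\DD(r')$ that is annihilated by the finitely many $\mu_\OO$ in question.

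Take $\gamma=1$. By \eqref{eq:average}, for a small $\epsilon$ the value of $T_1$ on $\gg[\epsilon]^\perp$ is the dimension of the space of $\exp\gg[\epsilon]$-fixed vectors, and so it is positive. By Proposition~\ref{propn:cells}, $T_1$ is therefore nonzero on some $C_2$-cell. Let $Z_\pi$ be a center of such a cell. By Proposition~\ref{propn:occurs}, there is a pair $(\aaa_\pi,X'_\pi)$ that occurs in $\pi$ and satisfies
\begin{equation}\label{eq:base}
X'_\pi+\aaa_\pi^\perp\subset\lsup G(Z_\pi+\gg[C]).
\end{equation}

Now let $\gamma$ and $r\ge\sigma$ be arbitrary. Let $\mathcal Z$ be the set of centers of the $C_2r$-cells in $\mm$ on which $T_\gamma$ is nonzero. If $Z\in\mathcal Z$, then $Z+\gg[Cr]$ meets $\lsup G(Z_\pi+\gg[Cr])$, by Proposition~\ref{propn:occurs}, Lemma~\ref{lem:intertwine}, and \eqref{eq:base}. Apply Lemma~\ref{lem:rigid} to $\bG$ and the union of the families $\TT$. We obtain a finite set $\mathcal F\subset G$, independent of $\pi$, $\gamma$, and $r$, such that
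\begin{equation}\label{eq:centers}
\mathcal Z\subset\bigcup_{g\in\mathcal F}\lsup g(Z_\pi+\gg[Cr]).
\end{equation}
By Proposition~\ref{propn:blocks}, there is therefore a constant $C_3$ with the following property. If $f\in\DD(C_1C_2r)$, and the orbital integrals of $f$ vanish on
\begin{equation}\label{eq:region}
\bigcup_{g\in\mathcal F}\ \bigcup_{\ttt\in\TT}
\Bigl(\bigl(\ttt\cap\lsup g(Z_\pi+\gg[C_3r])\bigr)+\mm[C_3r]\Bigr),
\end{equation}
then $T_\gamma(f)=0$.

Suppose that $\gamma=1$ and $r=1$. Then \eqref{eq:region} lies in $\bigcup_{g\in\mathcal F}\lsup g(Z_\pi+\gg[C])$. Let $X_\pi$ be the element that Proposition~\ref{propn:germs} attaches to $Z_\pi$ and this radius $C$. Then $|X_\pi-Z_\pi|$ is bounded. Let $f\in\DD(C')$, with $C'$ large, be annihilated by the orbital integrals in (1). Applying Proposition~\ref{propn:germs} to $f\circ\Ad g$ for each $g\in\mathcal F$, we see that the orbital integrals of $f$ vanish on \eqref{eq:region}. So $T_1(f)=0$, which proves (1).

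In general, consider the sets $\ttt\cap\lsup g(X_\pi+\gg[Cr])$, for $g\in\mathcal F$ and $\ttt\in\TT$. Choose a point $Z_i$ in each one that is nonempty. There are boundedly many $Z_i$. If the constants $C$ and $C'$ are large, then the balls $Z_i+\mm[C'r]$ cover \eqref{eq:region}, not only for $\pi$ but for every $\pi'$ with $|X_{\pi'}-X_\pi|\le r$. Let $X_i$ be the element that Proposition~\ref{propn:germs} attaches to $Z_i$ and $C'r$, and put $\mathcal S=\bigcup_i\Orb(X_i)$. Then $T_\gamma$ has an expansion indexed by $\mathcal S$ on $\DD(C''r)$, for a constant $C''$. Each orbit in $\Orb(X_i)$ meets every neighborhood of $X_i$, and $|X_i-Z_i|$ is at most a constant times $r$. This proves (2) and the first part of (3).

If $|X_\pi|\le r$, then \eqref{eq:region} lies in a single ball $\mm[Cr]$, and we use Proposition~\ref{propn:germs} with $Z=0$.
\end{proof}

\begin{rmk}\label{rmk:base}
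We shall continue to use $Z_\pi$ and the pair $(\aaa_\pi,X'_\pi)$. By Proposition~\ref{propn:occurs}, there are constants $R_0$ and $\epsilon_0$ such that $\aaa_\pi=\gg[\epsilon_0]_+$ and $\|X'_\pi-Z_\pi\|_-\le R_0$, for the norms attached to $(Z_\pi,R_0)$.

By Lemma~\ref{lem:intertwine}, for every pair $(\aaa,X)$ that occurs in $\pi$, the coset $X+\aaa^\perp$ meets $\lsup G(X_\pi+\gg[C])$. By \eqref{eq:base} and Lemma~\ref{lem:rigid}, this property determines $X_\pi$ up to conjugacy and bounded error. The case of a torus shows that one cannot expect more.
\end{rmk}

\begin{cor}\label{cor:depth}
The difference $\rho(\pi)-\log_q\max\{1,|X_\pi|\}$ is bounded. Consequently there is $C$ such that, for all $\pi$ and all semisimple $\gamma$, the nilpotent expansion \eqref{eq:lce} holds whenever the eigenvalues of $Y$ have valuation at least $\max\{\rho(\pi),s(\gamma)\}+C$.
\end{cor}

\begin{proof}
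Let $n\ge0$ be the least integer such that $\exp\gg[c_0q^{-n}]$ fixes a nonzero vector. Then $\rho(\pi)-n$ is bounded, because the Moy--Prasad subgroups \cite{MP} at the points of a fixed alcove are uniformly commensurate with these groups. The pair $(\gg[c_0q^{-n}],0)$ occurs in $\pi$, so $|X_\pi|\le Cq^n$ by Remark~\ref{rmk:base}.

Conversely, put $t=\max\{1,|X_\pi|\}$. The weights attached to $(Z_\pi,R_0)$ are at most $Ct^{1/2}$. So $\aaa_\pi\supset\gg[c/t]$ and $|X'_\pi|\le Ct$. Hence $\exp\gg[c/t]$ fixes a nonzero vector when $c$ is small, and $q^n\le Ct$. The last statement now follows from Theorem~\ref{thm:main}(3).
\end{proof}

\begin{rmk}
If $\gamma$ is regular, then $\bM^\circ$ is a torus, and the theorem says that
\[
\Theta_\pi(\gamma\exp Y)=\sum_ic_i\,\psi(\tr X_iY)
\]
on a neighborhood of $\gamma$ that is independent of $\pi$. There are at most $C$ terms, and the $X_i$ lie near conjugates of $X_\pi$. This is the counterpart of Harish-Chandra's formula for a character on a Cartan subgroup of a real group. If $\bG$ is connected and $X_\pi$ is regular, then the sum in part (1) has a single term, and one obtains a formula of Murnaghan's type for arbitrary $p$.
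\end{rmk}

\section{Discrete series}\label{sec:discrete}

In this section $\bG$ is connected and semisimple, of absolute rank $\ell$. Fix a Haar measure on $G$, and let $d(\pi)$ denote the formal degree.

\begin{thm}\label{thm:finite}
There is $C$ such that, for each $X\in\gg$, at most $C$ discrete series representations satisfy $|X_\pi-X|\le1$. In particular, the number of discrete series representations of depth at most $t$ is $O(q^{t\ell})$.
\end{thm}

\begin{proof}
There are finitely many classes of elliptic maximal tori, and each such torus is compact. So a set of representatives is covered by finitely many of the sets $\gamma\exp\mm(1/(Cq^{s(\gamma)}))$ from Theorem~\ref{thm:main}. The cover does not depend on $\pi$. By part (3) of that theorem, the restrictions to the elliptic regular set of the characters in question span a space of bounded dimension. These restrictions are linearly independent, by the orthogonality relations \cite{Clozel91}.

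For the last statement, Corollary~\ref{cor:depth} places $X_\pi$ in one of finitely many $\ell$-dimensional balls of radius $Cq^t$.
\end{proof}

For $X\in\gg$, put $\Delta(X)=\prod_\lambda\max\{1,|\lambda|\}^{1/2}$, where $\lambda$ runs over the eigenvalues of $\ad X$, with multiplicity. Lemma~\ref{lem:spectra}, applied to $\ad$, shows that $\Delta\asymp\Delta(X_\pi)$ on $\lsup G(Z_\pi+\gg[C])$.

\begin{thm}\label{thm:degree}
As $\pi$ ranges over the discrete series of $G$, we have $d(\pi)\asymp\Delta(X_\pi)$.
\end{thm}

\begin{proof}
For any pair $(\aaa,X)$, the Plancherel formula gives
\begin{equation}\label{eq:plancherel}
d(\pi)\cdot\operatorname{rank}E_{\aaa,X}\le\vol(\exp\aaa)^{-1}.
\end{equation}
By \eqref{eq:dual}, $\vol(\exp\aaa_\pi)\asymp\Delta(X_\pi)^{-1}$. This gives the upper bound.

The lower bound rests on a divisibility. Let $F$ run over representatives for the $G$-orbits of facets in the building, and let $G_F$ be the stabilizer of $F$. The Euler--Poincar\'e function of Schneider and Stuhler is a pseudo-coefficient of $\pi$, and its value at the identity is $d(\pi)$ \cite[\S III.4]{SS}. That is,
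\[
d(\pi)=\sum_F(-1)^{\dim F}\,\frac{\dim V_F}{\vol G_F},
\]
where each $V_F$ is a finite-dimensional $G_F$-stable subspace of $\pi$. Fix a small lattice $\Lambda=\gg[\epsilon]$ such that $K=\exp\Lambda$ lies in every $G_F$. The irreducible representations of $K$ have $p$-power dimension. If $D$ is the least dimension of one that occurs in $\pi$, then $D$ divides every $\dim V_F$. So $d(\pi)/D$ is a positive element of a fixed discrete subgroup of $\mathbb R$, and $d(\pi)\ge cD$. It remains to show that $\dim\tau\ge c\Delta(X_\pi)$ for each irreducible $\tau\subset\pi|_K$.

Put $\Lambda'=2\Lambda$. By Kirillov theory \cite{Howe77,BoSa}, if $\Lambda$ is small enough, then there is a $K$-orbit $\Omega\subset\gg/\Lambda'^\perp$ such that
\[
\tr\tau(\exp Y)=\frac{\dim\tau}{\#\Omega}\sum_{X\in\Omega}\psi(\tr XY)\qquad\text{for $Y\in\Lambda'$}.
\]
The squared norm of this character on $\exp\Lambda'$ is $(\dim\tau)^2/\#\Omega$, and it is at least one. So $\dim\tau\ge(\#\Omega)^{1/2}$.

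Since $\pi$ is irreducible, there is $g$ such that $\lsup g\chi_{X'_\pi}$ occurs in the restriction of $\tau$ to $\exp(\Lambda'\cap\lsup g\aaa_\pi)$. By the character formula, some element of $\Omega$ has a representative $X$ in $\lsup g(X'_\pi+\aaa_\pi^\perp)$. By \eqref{eq:base}, $\Delta(X)\asymp\Delta(X_\pi)$.

For $Y\in\Lambda$, the operator $(e^{\ad Y}-1)/\ad Y$ is an automorphism of $\Lambda'^\perp$. So $\exp Y$ fixes $X+\Lambda'^\perp$ if and only if $[Y,X]\in\Lambda'^\perp$. By the theory of elementary divisors,
\[
\#\Omega=[\Lambda:\Lambda\cap(\ad X)^{-1}\Lambda'^\perp]
\asymp\max_j\bigl\|{\textstyle\bigwedge^j}\ad X\bigr\|\ge\Delta(X)^2,
\]
where the operator norms are those defined by $\Lambda$. This completes the proof.
\end{proof}

If a supercuspidal representation is compactly induced, then it has a nonzero matrix coefficient supported in one of finitely many maximal compact subgroups. We can prove a weaker statement for all supercuspidal representations. The last step of the proof adapts an idea from Bernstein's proof of uniform admissibility \cite{Bernstein}.

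\begin{thm}\label{thm:support}
There is a compact subset of $G$ that contains the support of a nonzero matrix coefficient of every irreducible supercuspidal representation of $G$.
\end{thm}

\begin{proof}
We shall choose a large constant $A'$, and then a larger constant $A$. Apply Lemma~\ref{lem:gap} to $Z_\pi$ with $r=1$, to obtain $r_1$ and $X$. Let $\bH$ be the centralizer of $X$. It belongs to a finite list. Put $R=A'r_1$, and use the norms attached to $(X,R)$. For $A'$ large, they coincide with those attached to $(Z_\pi,R)$.

By \eqref{eq:dual}, there is $C'$, independent of $A$ and $A'$, such that $\aaa=\gg[C'/R]_+$ satisfies $\aaa^\perp\subset\gg[c_0R]_-$. The weights for $(Z_\pi,R_0)$ exceed those for $(Z_\pi,R)$ by a factor of at most $(R/R_0)^{1/2}$. Hence, for $A'$ large, Remark~\ref{rmk:base} shows that $\aaa\subset\aaa_\pi$, and that both $X'_\pi-Z_\pi$ and $Z_\pi-X$ lie in $\aaa^\perp$. So $(\aaa,X)$ is a pair that occurs in $\pi$. Let $v\ne0$ be an eigenvector. Take $A$ so large that $R<|N!|\,\delta(X)$. From now on $R\asymp1$.

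Suppose that $\langle\pi(g)v,v\rangle\ne0$. By Lemmas~\ref{lem:intertwine} and~\ref{lem:chart}, we have $\lsup u(X+Y)=\lsup{gu'}(X+Y')$. Here $Y,Y'\in\hh[c_0R]_b$, and $u$ and $u'$ are exponentials of elements of $\gg[c_0]_+$. By Lemma~\ref{lem:descent}(1), $u^{-1}gu'\in H$. Let $S$ be a maximal split torus of $H$, and let $\Gamma$ be the group of values at $\varpi$ of its cocharacters. By the Cartan decomposition, there is a compact set $\Omega_H\subset H$ with $H=\Omega_H\Gamma\Omega_H$. Thus
\[
g=uh_1ah_2u'^{-1},\qquad h_1,h_2\in\Omega_H,\quad a\in\Gamma.
\]
It is enough to confine $a$ to a finite set that depends only on $H$.

Choose a frame that diagonalizes both $S$ and $X$, and let $\aaa'=\gg[c]_+$ be computed in this frame. Changing the frame, or conjugating by an element of $\Omega_H^{\pm1}$, preserves the subspaces $\gg_\omega$. So it changes $\|\cdot\|_\pm$ by a bounded factor. Conjugation by $u^{-1}$ or $u'^{-1}$ preserves the original norms and moves $X$ within $X+\gg[c_0R]_-$. It follows that, if $c$ is small, then for $y=h_2u'^{-1}$ and for $y=h_1^{-1}u^{-1}$ we have
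\[
\aaa'\subset\lsup y\aaa,\qquad\lsup yX-X\in\aaa'^\perp.
\]
So both vectors $\pi(y)v$ lie in the image of $E:=E_{\aaa',X}$, and hence $E\pi(a)E\ne0$. By \eqref{eq:dual}, \eqref{eq:plancherel}, and Theorem~\ref{thm:degree}, the rank of $E$ is at most a constant $C$.

The nonzero weights of $S$ in $\gg$ divide $\Gamma$ into finitely many closed chambers, each of which is a finitely generated monoid. The lattice $\aaa'$ is graded by these weights. Given a chamber, Remark~\ref{rmk:contraction} therefore yields a factorization $\exp\aaa'=J^+J^0J^-$. Here $J^0$ centralizes $S$, and $\lsup aJ^+\subset J^+$ and $\lsup{a^{-1}}J^-\subset J^-$ for all $a$ in the chamber. The character $\chi_X$ is trivial on $J^\pm$, because $S$ fixes $X$. Consequently
\[
E\pi(a)E\pi(a')E=E\pi(aa')E
\]
for $a$ and $a'$ in the chamber. Let $a_1,\dots,a_n$ be nontrivial generators of the chamber. The matrix coefficients of $\pi$ have compact support, so each $E\pi(a_j)E$ is nilpotent. Its $C$th power is then zero. Hence $E\pi(\prod_ja_j^{n_j})E=0$ unless all $n_j<C$, and this leaves finitely many possibilities for $a$.
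\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} J.~D. Adler and S.~DeBacker, \emph{Murnaghan--Kirillov theory for supercuspidal representations of tame general linear groups}, J. Reine Angew. Math. \textbf{575} (2004).

\bibitem{AK} J.~D. Adler and J.~Korman, \emph{The local character expansion near a tame, semisimple element}, Amer. J. Math. \textbf{129} (2007), 381--403.

\bibitem{Bernstein} J.~Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem{BoSe} A.~Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964).

\bibitem{Bourbaki} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres 2 et 3, Hermann, 1972.

\bibitem{BoSa} M.~Boyarchenko and M.~Sabitova, \emph{The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem}, Israel J. Math. \textbf{165} (2008).

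\bibitem{Clozel87} L.~Clozel, \emph{Characters of non-connected, reductive $p$-adic groups}, Canad. J. Math. \textbf{39} (1987).

\bibitem{Clozel91} L.~Clozel, \emph{Invariant harmonic analysis on the Schwartz space of a reductive $p$-adic group}, in Harmonic analysis on reductive groups, Progr. Math. 101, Birkh\"auser, 1991.

\bibitem{DeBacker} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem{DS} S.~DeBacker and L.~Spice, \emph{Stability of character sums for positive-depth, supercuspidal representations}, J. Reine Angew. Math. \textbf{742} (2018).

\bibitem{FKS} J.~Fintzen, T.~Kaletha, and L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. \textbf{172} (2023).

\bibitem{GLMS} I.~Glazer, E.~Lapid, Z.~Mao, and M.~Shusterman, \emph{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

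\bibitem{HC65} Harish-Chandra, \emph{Invariant eigendistributions on a semisimple Lie group}, Trans. Amer. Math. Soc. \textbf{119} (1965), 457--508.

\bibitem{HC70} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, notes by G.~van Dijk, Lecture Notes in Math. 162, Springer, 1970.

\bibitem{Queens} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S.~DeBacker and P.~J. Sally, Jr., Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

\bibitem{Howe74} R.~Howe, \emph{The Fourier transform and germs of characters (case of $GL_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974).

\bibitem{Howe77} R.~Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. \textbf{73} (1977).

\bibitem{HNS} Y.~Hu, P.~Nelson, and A.~Saha, \emph{Some analytic aspects of automorphic forms on $GL(2)$ of minimal type}, Comment. Math. Helv. \textbf{94} (2019).

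\bibitem{KM03} J.-L. Kim and F.~Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. \textbf{125} (2003).

\bibitem{KM06} J.-L. Kim and F.~Murnaghan, \emph{$K$-types and $\Gamma$-asymptotic expansions}, J. Reine Angew. Math. \textbf{592} (2006).

\bibitem{LS} E.~Lapid and M.~Shusterman, \emph{Supercuspidal, discrete, and elliptic densities for reductive groups over non-archimedean local fields}, arXiv:2611.09555.

\bibitem{Luna} D.~Luna, \emph{Slices \'etales}, Bull. Soc. Math. France, M\'em. \textbf{33} (1973).

\bibitem{MS} R.~Meyer and M.~Solleveld, \emph{Characters and growth of admissible representations of reductive $p$-adic groups}, J. Inst. Math. Jussieu \textbf{11} (2012).

\bibitem{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem{Murnaghan} F.~Murnaghan, \emph{Local character expansions and Shalika germs for $GL(n)$}, Math. Ann. \textbf{304} (1996).

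\bibitem{Rao} R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. \textbf{96} (1972).

\bibitem{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem{Spice} L.~Spice, \emph{Explicit asymptotic expansions for tame supercuspidal characters}, Compos. Math. \textbf{154} (2018).

\bibitem{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).

\end{thebibliography}

\end{document}
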